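\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{Prop}{Proposition}[section]
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Conj}[Prop]{Conjecture}
\newtheorem*{Thm0}{Theorem}

\theoremstyle{definition}
\newtheorem{Ex}[Prop]{Example}
\newtheorem{Def}[Prop]{Definition}

\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\gst}{g_{\mathrm{st}}}
\newcommand{\gsttop}{g_{\mathrm{st}}^{\mathrm{top}}}
\newcommand{\gtop}{g_4^{\mathrm{top}}}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{Irrational values of the stable 4-genus}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a knot whose stable 4-genus is irrational, and two knots on whose span the unit ball of the stable 4-genus is not a polygon.
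This answers three questions of Livingston, in both the smooth and the topological category.
We also show that no algorithm decides whether the stable 4-genus of a knot equals half its signature.
The proofs encode tiling problems in Seifert surfaces and obtain sharp bounds from Casson--Gordon invariants.
\end{abstract}

\maketitle

\section{Introduction}

Write $\mathcal{C}$ for the group of smooth concordance classes of knots in $S^3$, and $g_4$ and $\gtop$ for the smooth and the topological 4-genus.
Wang \cite{Wang} filtered $\mathcal{C}$ by the subgroups generated by knots of bounded Seifert genus, and proved that the quotients of $\mathcal{C}$ by these subgroups are large.
The same paper introduces the subgroup $\mathcal{H}_k$ generated by the knots with $g_4\leqslant k$ and conjectures that it is always proper.
However, $\mathcal{H}_1$ is already all of $\mathcal{C}$ (Proposition \ref{H1}).
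So the 4-genus does not filter $\mathcal{C}$. It is a length function, and its interaction with the group law is measured by growth rates.

\begin{Def}(\cite{Liv}) The \emph{stable 4-genus} of a knot $K$ and its topological version are
$$\gst(K):=\lim_{n\to\infty}\frac{g_4(nK)}{n},\qquad \gsttop(K):=\lim_{n\to\infty}\frac{\gtop(nK)}{n}.$$\end{Def}

Both extend to seminorms on $\mathcal{C}\otimes\mathbb{Q}$, and $\frac12|\sigma(K)|\leqslant\gsttop(K)\leqslant\gst(K)$, where $\sigma$ is the signature.
Livingston showed that they need not be integers.

\begin{Thm0}\emph{(\cite{Liv})} For each $\epsilon>0$ there is a knot $K$ with $\frac12(1-\epsilon)\leqslant\gst(K)\leqslant\frac12$.\end{Thm0}

Further estimates are due to Baader and Lewark \cite{BL} for alternating knots and to Iltgen \cite{Ilt} for twist knots.
The stable 4-genus is analogous to stable commutator length, and \cite{BK} relates the two through braid groups.
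Stable commutator length is rational and polyhedral in free groups \cite{Cal}, but it can be irrational in finitely presented groups \cite{Zhu}.
Questions 3, 4 and 5 at the end of \cite{Liv} ask how the stable 4-genus behaves in these respects.
Is $\gst(K)$ always rational? Is it always equal to $g_4(nK)/n$ for some $n$? Is the unit ball on the span of finitely many knots always a finite sided polyhedron?

Our main results are as follows.

\begin{Thm}\label{irrational} There is a knot $K$ with $$\gst(K)=\gsttop(K)=\tfrac12\sigma(K)+7-3\sqrt5.$$\end{Thm}

\begin{Thm}\label{ball} There are two knots on whose span in $\mathcal{C}\otimes\mathbb{Q}$ neither the unit ball of $\gst$ nor that of $\gsttop$ is a finite sided polyhedron.\end{Thm}

\begin{Thm}\label{undecidable} No algorithm decides, from a diagram of a knot $K$, whether $\gst(K)=\frac12|\sigma(K)|$. The same is true for $\gsttop$.\end{Thm}

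An irrational number is never of the form $g_4(nK)/n$, so we obtain

\begin{Cor} All three of Livingston's questions above have a negative answer, both smoothly and topologically.\end{Cor}

The three theorems come from one statement, Theorem \ref{main}, which turns a finite set of tiles into a knot.
A planar arrangement of the tiles yields a smooth surface bounded by a multiple of the knot.
Conversely, a locally flat surface of nearly the same genus yields an abstract gluing of the tiles with few errors.

The starting point is Livingston's proof of the theorem quoted above.
There a Seifert surface is surgered along a curve of type $J\#-J$, and Gilmer's bound \cite{Gil82} is applied with companions of large signature.
That method leaves an error $\epsilon$, which cannot be tolerated if one wants to prove irrationality.
We remove it by making both halves of Gilmer's bound, the dimension count and the signature inequality, sharp at the same time.

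Our knots are enormous, and we have not tried to make them small.
We say nothing about Livingston's first question, whether $\gst$ vanishes only on torsion; see also \cite{CMP}.
We expect the following, but cannot prove it.

\begin{Conj} The stable 4-genus takes a transcendental value, and even a value that is not a computable real number.\end{Conj}

Section 2 introduces tiles and states Theorem \ref{main}. Section 3 builds the knots and proves the upper bound.
Section 4 proves the lower bound. Section 5 deduces Theorems \ref{irrational}, \ref{ball} and \ref{undecidable}.

\section{A first glance at the 4-genus of sums}

We begin with two elementary facts.

\begin{Prop}\label{H1} $\mathcal{C}$ is generated by knots of 4-genus at most one.\end{Prop}

\textbf{Proof.} Let $K=K_0,K_1,\cdots,K_l$ be a sequence of crossing changes ending at the unknot.
Each $K_{j-1}\#-K_j$ is one crossing change away from a slice knot, and the sum of these knots is concordant to $K$.\hfill$\Box$

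\begin{Lem}\label{surgery} Let $F$ be a Seifert surface of genus $G$ for $K$.
Suppose $F$ contains $k$ disjoint, homologically independent simple closed curves of surface framing zero that form a smoothly slice link. Then $g_4(K)\leqslant G-k$.\end{Lem}

\textbf{Proof.} Replace an annulus around each curve by two parallel copies of its slice disc.\hfill$\Box$

\medskip

In our examples the curves will correspond to the vertices of a tiling. Fix two disjoint finite sets of labels, called horizontal and vertical.

\begin{Def} A \emph{tile} is a rectangle whose left and right sides carry vertical labels.
Its top is either blank or a single side with a horizontal label.
Its bottom is either blank or divided into one or more sides with horizontal labels. The top and bottom are not both blank.
Sides are oriented rightwards or downwards.
The \emph{corners} of a tile are the endpoints of its horizontal sides. They are of five kinds: NW, NE, SW, SE, and S, the last being a point between two bottom sides.

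In a finite family of tiles, consider a set consisting of one NW corner, one NE corner, and either one S corner or one SW and one SE corner.
One top side and one bottom side start at these corners, and we say that they are \emph{paired}.
In the same way we pair the two horizontal sides that end there, the left and right sides that start there, and the left and right sides that end there, if any.
The set is a \emph{vertex} if paired sides have equal labels.

A \emph{gluing} is a collection of disjoint vertices.
A tile is \emph{regular} if each of its corners lies in a vertex of the gluing, and each of its sides with two corners is paired with the same side at both of them.
The \emph{defect} $d$ of the gluing is the number of irregular tiles.\end{Def}

A gluing need not be planar. A \emph{patch} is an arrangement of some of the tiles in the plane, without overlaps. Tiles may be stretched horizontally, but not rotated or reflected.
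Sides that meet in more than a point must coincide, have the same label, and have corners at the same ends.
We write $V$ for the number of points of the patch at which the corners form a vertex.

\begin{Def} A \emph{menu} of \emph{size} $m\geqslant1$ is a nonempty finite list of \emph{options}.
Each option is a finite family of tiles with $m$ top sides and $m$ bottom sides in total, together with a \emph{price}, which is 0 or 1.\end{Def}

\begin{Ex}\label{domino} A domino system, that is, a finite set of squares with labelled sides, gives a menu of size 1. Each option is a single square and has price 0.\end{Ex}

We will associate a knot to each menu. For a connected sum of such knots, a \emph{selection} is a choice of one option for each summand.
We write $c$ for its total price and $m$ for the total size of the menus.

\begin{Thm}\label{main} Given finitely many menus, there is a knot for each of them with the following property.
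Let $K$ be any connected sum of copies of these knots, and put $s=\frac12\sigma(K)$.

(1) For every selection and every patch made from its tiles, $$g_4(K)\leqslant s+c+(m-V).$$

(2) There are a selection and a gluing of its tiles such that $$\gtop(K)\geqslant s+c+10^{-4}d.$$\end{Thm}

It is essential that the constant $10^{-4}$ does not depend on the menus.

\section{Surfaces from tiles}

Fix $Q=160$ and a prime $p>4^Q$. Let $\zeta=e^{2\pi i/p}$, and let $\omega$ be a transcendental number on the unit circle.
For a Seifert matrix $A$ of $K$, let $\sigma_K(\omega)$ be the signature of $(1-\omega)A+(1-\bar\omega)A^T$.
Our Seifert surfaces are discs with bands, and $\mu_b$ denotes a small circle around the band $b$.

\subsection{The pieces}

Place a tile in the plane $\Pi\subset\mathbb{R}^3$. From the sphere $\Pi\cup\{\infty\}$ remove a thin open star, centred in the tile, with one arm pointing towards each corner.
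A disc remains. Bridge each arm by an unknotted arch above $\Pi$, called a \emph{corner band}.
Twist it to have framing $2p$ at an S corner and framing $p$ at any other corner.
Each corner band has two legs, which face the two sides of the tile at that corner. This surface is a \emph{tile piece}.
A \emph{hub piece} is made in the same way from a star with one arm, and its \emph{hub band} has framing $-4p$.
Boundary connected sums of pieces are always taken along the boundary component at the centre of the star.

To each of these bands $b$ add a \emph{dual band} $b^*$, whose feet interleave with those of $b$ only. The boundary of the piece becomes a knot.
By twisting the dual bands and passing them through other bands, we arrange that the Seifert matrix of the piece is a block sum of matrices
\begin{equation}\label{block}\begin{pmatrix}a&(p+1)/2\\(p-1)/2&a^*\end{pmatrix}.\end{equation}
Here $a$ is the framing of $b$, and $a^*$ is a large positive multiple of $p$.
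At $\omega$, $-\omega$ and $-1$, such a block has signature 2 if $a>0$ and signature 0 if $a\leqslant0$.

We need one more piece. Let $F_0$ be the boundary connected sum of two genus one surfaces, with bands $z,z^*$ and $y,y^*$.
Each has unknotted cores and Seifert matrix \eqref{block} with $a=a^*=0$.
Join two parallel meridian discs of $y$, with opposite orientations, by a short strip, so that the boundary of the resulting disc is split from $F_0$.
Then pass the strip once across the band $z$. Call the boundary of the new disc $\delta$.
This disc meets no band but $y$, and $\delta$ is split from the surface once $z$ is deleted.

The \emph{switch} is obtained from $F_0$ by $-1$ surgery on $N$ parallel copies of $\delta$ and on $N$ parallel copies of $\mu_{y^*}$.
The number $N$ is a multiple of $p$, to be fixed in Lemma \ref{switch}.
The only change in the Seifert matrix is that $y^*$ now has framing $N$.
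In the switch, the core of $z$ is a 0-framed unknot, and the cores of $z^*$ and $y$ form a 0-framed trivial link.

Given a menu of size $m$, take one tile piece for each tile of each option, $m$ hub pieces, and one switch.
Attach them all to one disc by boundary connected sum, and let $R$ be the boundary.
If $s$ is the number of corner bands, this surface has genus $s+m+2$, and
\begin{equation}\label{classical}\sigma_R(\omega)=\sigma_R(-\omega)=\sigma(R)=2s.\end{equation}

To an option $o$ we assign a set $B_o$ of bands. Its \emph{heavy} bands are the corner bands of the tiles of $o$ and all the hub bands.
Its \emph{light} bands are $z^*$ and $y$ if the price is 0, and $z$ alone if the price is 1.
A band is \emph{forbidden} if it lies in no $B_o$. Two bands that are not forbidden are \emph{incompatible} if no $B_o$ contains both.
Note that a set of bands with no forbidden band and no incompatible pair lies in a single $B_o$.

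\subsection{The infections}

Define even functions on $\F_p$ by
$$f(x)=\begin{cases}1&x=\pm1,\\-1&x=\pm2,\\0&\text{otherwise,}\end{cases}\qquad q(x)=\begin{cases}1&x\neq0,\\0&x=0.\end{cases}$$
Signatures at distinct points of the open upper half circle are linearly independent functions on knots \cite{CL}.
So there are an integer $M_0>0$ and two knots for which $2\sigma(\zeta^x)$ equals $M_0f(x)$ and $M_0q(x)$ respectively.
We may assume they are reversible, by adding to each its reverse and doubling $M_0$.

A \emph{type} is either the symbol $*$ or a pair $(\lambda,j)$, where $\lambda$ is a label and $j\in\{1,2,3\}$. Identify the types with distinct integers $\nu\geqslant0$.
Let $M$ be a multiple of $M_0$, to be fixed in Section \ref{ours}. Connected sums of our two knots give reversible knots $J_\nu$ and $J$ with
$$2\sigma_{J_\nu}(\zeta^x)=MQ^\nu f(x),\qquad 2\sigma_J(\zeta^x)=Mq(x).$$

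To \emph{infect} along an unknot by a knot is to tie the strands passing through it into that knot, with zero framing.
The knot of the menu is obtained from $R$ by the following infections, along an unlink in the complement of the surface.

\smallskip
(a) Consider a top or left side with label $\lambda$, running from the corner band $b_1$ to the corner band $b_2$.
Take a ball that meets the surface in short segments of the two legs facing this side.
In the ball take an unlink $\eta_1,\eta_2,\eta_3$, where $\eta_1=\mu_{b_1}$, $\eta_2=\mu_{b_2}$, and $\eta_3$ links the cores of $b_1$ and $b_2$ once and twice respectively.
Infect along $\eta_j$ by $J_{(\lambda,j)}$. If the side has only one corner, use only the meridian at that corner.
Use one fixed picture for all such sides. For a bottom or right side, use its mirror image in the vertical plane over the side, so that the companions are $-J_{(\lambda,j)}$.

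(b) Tie $J_*$ into each NW band and $-J_*$ into each hub band.

(c) Tie $J$ into each forbidden band. For each incompatible pair $b,b'$, tie $J$ into both bands, and infect by $-J$ along the boundary of a disc that crosses $b$ once and $b'$ once.
These discs miss the rest of the surface, each other, and the balls in (a).
\smallskip

The infections do not change the Seifert matrix.

\subsection{The upper bound}

\

\textbf{Proof of Theorem \ref{main}(1).} Suppose $K$ has $n$ summands. The boundary connected sum $F$ of their surfaces has genus $s+m+2n$.
Let $F'\subset F$ be obtained by keeping, in each summand, only the bands in $B_o$ for the selected option $o$.

Each disc in (c) meets at most one band of $F'$, so it shrinks within itself to a meridian disc or to nothing.
Thus the only effect of (c) on $F'$ is to tie copies of the slice knot $J\#-J$ into bands.
Apart from these, $F'$ is a boundary connected sum of the selected tile pieces and $m$ hub pieces, without dual bands and infected as in (a) and (b), together with $n$ subsurfaces of switches.
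The cores of the light bands give $2n-c$ curves of framing zero. They form a slice link, split from everything else.

Now draw the patch in $\Pi$, and give each of its tiles its star and bands.
Around each vertex $v$ of the patch draw a circle $\gamma_v$, which passes over the corner bands at $v$.
Each vertex uses a NW corner, so $V\leqslant m$, and we can place a hub piece on each $\gamma_v$.
Its centre lies outside the circle, and $\gamma_v$ passes over its band.
Finally, cut the plane along a tree that joins the centres of all the stars and avoids the circles and the feet of the bands.
The surface we get is a boundary connected sum of the pieces used.
Such a sum does not depend, up to isotopy, on how its summands are arranged, because a summand can be shrunk and slid along the boundary.
Hence we may regard the $\gamma_v$ as disjoint curves on $F'$.

The framing of $\gamma_v$ is $p+p+p+p-4p=0$ or $p+p+2p-4p=0$.
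Before the infections, the $\gamma_v$ form a trivial link, since they project to disjoint circles in $\Pi$.
The infections (b) and (c) add only slice local knots to them.
Suppose some $\gamma_v$ crosses a side. Then two tiles of the patch meet along that side, and the one or two curves crossing it pass through a ball from (a) and then through its mirror image.
A string link followed by its mirror image is concordant to the trivial string link. So the $\gamma_v$ form a slice link.

Each of our $V+2n-c$ curves runs over a band that the others avoid, so they are homologically independent. Lemma \ref{surgery} completes the proof.\hfill$\Box$

\section{Obstruction by Casson--Gordon invariant}

\subsection{The invariant and Gilmer's bound}

Let $\Sigma(K)$ be the double branched cover and $Y_K$ the zero surgery of $K$. Put $X(K)=\mathrm{Hom}(H_1(\Sigma(K)),\F_p)$.
A character $\chi\in X(K)$ determines a homomorphism from $\pi_1(Y_K)$ to $\Z/p\rtimes\Z$, where the meridian generates $\Z$ and acts by $-1$.
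Compose it with the representation that sends the meridian to $\omega\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $x\in\Z/p$ to $\mathrm{diag}(\zeta^x,\zeta^{-x})$.
This gives $\alpha\colon\pi_1(Y_K)\to U(2)$.

Let $\rho(K,\chi)$ be the signature defect of $(Y_K,\alpha)$. Thus
$$\rho(K,\chi)=\sign_\alpha W-2\sign W$$
whenever $Y_K$ bounds a compact topological 4-manifold $W$ over which $\alpha$ extends through some $\Z/p^k\rtimes\Z$.
It is the sum of $\sigma(K)$ and the signature at $t=\omega^2$ of the invariant $\tau(K,\chi)$ of Casson and Gordon \cite{CG}.
We use the following standard properties.

\begin{Prop}\label{properties} \emph{(\cite{Gil83,Lit})}

(1) $\rho(K\#K',\chi\oplus\chi')=\rho(K,\chi)+\rho(K',\chi')$;

(2) $\rho(K,0)=\sigma_K(\omega)+\sigma_K(-\omega)$;

(3) infection by a knot $J'$ along a curve $\eta$ in the complement of a Seifert surface adds $2\sigma_{J'}(\zeta^{\chi(\eta)})$ to $\rho(K,\chi)$.\end{Prop}

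The next result is Gilmer's theorem \cite{Gil82}, with the signature taken at $t=\omega^2$ instead of $t=1$. We recall the proof.

\begin{Prop}\label{gilmer} Let $h=\gtop(K)$. There is a subspace $U\subset X(K)$ with $\dim U\geqslant\frac12\dim X(K)-h$ such that $|\rho(K,\chi)|\leqslant4h$ for all $\chi\in U$.\end{Prop}

\textbf{Proof.} Glue the product of a handlebody and a circle to the exterior of a minimal surface.
As in \cite{Cha}, this gives $W$ with $\partial W=Y_K$, with $H_1(Y_K)\to H_1(W)$ an isomorphism, $H_2(W)=\Z^{2h}$ and $\sign W=0$.

Let $\Z^-$ be the local system on which the meridian acts by $-1$. Then $H:=H_1(Y_K;\Z^-)$ is $H_1(\Sigma(K))$.
Let $I$ be the image of $H$ in $H_1(W;\Z^-)$, and put $U=\mathrm{Hom}(I,\F_p)$.
By duality, the kernel of $H\to I$ is the image of $H^2(W;\Z^-)$ in $H^2(Y_K;\Z^-)\cong H$.
The torsion of $H^2(W;\Z^-)$ has image $\mathrm{Ext}(I,\Z)\cong I$. The free part has rank at most $\dim H_2(W;\F_2)=2h$.
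Comparing $p$-ranks gives $\dim X(K)\leqslant2\dim U+2h$.

Each $\chi\in U$ extends to a map from $H_1(W;\Z^-)$ to some $\Z/p^k$. So $\alpha$ extends over $W$, with entries in $\Z[\xi][\omega^{\pm1}]$, where $\xi$ is a primitive $p^k$th root of unity.
Since $\omega$ is transcendental, we may reduce modulo $1-\xi$ to the field $\F_p(t)$.
There $\alpha$ becomes the sum of the abelian representations sending the meridian to $t$ and to $-t$.
Betti numbers cannot drop under specialization, so
$$\dim H_2(W;\alpha)\leqslant2\dim H_2(W;\F_p(t))\leqslant2\dim H_2(W;\F_p)=4h.$$
This bounds $|\sign_\alpha W|$.\hfill$\Box$

\subsection{The invariant of our knots}\label{ours}

All our Seifert matrices satisfy $A+A^T\equiv0\pmod p$. So a character may take arbitrary values $\chi_b:=\chi(\mu_b)$ on the bands, and these values are coordinates on $X(K)$.
On the complement of the surface, $\alpha$ is diagonal and is given by $\chi$.
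Let $\chi^z$ be the character with coordinate 1 at $z$ and 0 at all other bands.

\begin{Lem}\label{switch} Let $S_N$ be the boundary of the switch. If $N$ is a sufficiently large multiple of $p$, then $\rho(S_N,\chi^z)\geqslant4$.\end{Lem}

\textbf{Proof.} Let $S'_N$ be defined like $S_N$, but with $\mu_y$ in place of $\delta$.
It is the connected sum of the knots bounding the handles $(z,z^*)$ and $(y,y^*)$.
The first has a ribbon disc obtained by cutting $z^*$, and $\alpha$ extends over its exterior because $\alpha(\mu_{z^*})=1$.
So it contributes 0, by the last paragraph of the preceding proof.
The second has a Seifert matrix with diagonal entries $N$, and $\chi^z$ vanishes on it.
Hence there is a multiple $N_0$ of $p$ with $\rho(S'_{N_0},\chi^z)=4$.

Let $Y$ be the zero surgery of $\partial F_0$. Form $W$ by attaching 0-framed 2-handles to $Y\times[0,1]$ along $\mu_y\times0$ and $\mu_{y^*}\times0$.
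The representation $\alpha$ extends over $W$. Let $E$ be the Hermitian intersection form on $H_2(W;\alpha)$.
In $Y\times1$, the curves $\mu_y$ and $\mu_{y^*}$ bound the extended cores of the handles, and $\delta$ bounds two parallel cores joined by a strip.
These discs induce the zero framings, and their parallel copies can be taken disjoint.
Intersection with them defines linear maps $\iota_y,\iota_{y^*},\iota_\delta\colon H_2(W;\alpha)\to\mathbb{C}^2$.
The two sheets of the disc for $\delta$ have opposite orientations, and their group elements differ by a meridian of $z$. Therefore
$$|\iota_\delta(w)|=|1-\zeta|\,|\iota_y(w)|.$$

Attach $-1$-framed 2-handles to $Y\times1$ along the $2N$ curves that define $S_N$.
This lowers the ordinary signature by $2N$. It also creates $2N$ disjoint spheres of square $-1$, which span a negative definite subspace of dimension $4N$ in twisted homology.
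The form on the orthogonal complement of this subspace is $E+N|\iota_\delta|^2+N|\iota_{y^*}|^2$. So
$$\rho(S_N,\chi^z)=\kappa+\sign\left(E+N|1-\zeta|^2|\iota_y|^2+N|\iota_{y^*}|^2\right),$$
where $\kappa=\rho(\partial F_0,\chi^z)-\sign E$. In the same way,
$$4=\rho(S'_{N_0},\chi^z)=\kappa+\sign\left(E+N_0|\iota_y|^2+N_0|\iota_{y^*}|^2\right).$$
For large $N$, the first form is the second plus a positive semidefinite form. So its signature is at least as large.\hfill$\Box$

\medskip

Fix such an $N$. By Proposition \ref{properties} and \eqref{classical}, the knot $R$ of a menu satisfies
\begin{equation}\label{base}\rho(R,0)=4s,\qquad\rho(R,\chi^z)\geqslant4s+4.\end{equation}
If $K$ is the infected knot, then
\begin{equation}\label{formula}\rho(K,\chi)=\rho(R,\chi)+M\Phi(\chi)+M\Psi(\chi),\end{equation}
where $\Phi$ comes from (a) and (b), and $\Psi$ comes from (c).

The function $\Phi$ is a sum of \emph{terms} $\pm Q^\nu f(\xi)$. Each term has a sign, a type $\nu$, and a linear functional $\xi$.
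For the types $(\lambda,3)$ the functional is $\pm\chi_{b_1}\pm2\chi_{b_2}$. For the other types it is a single coordinate, and we speak of a \emph{one-band term}.
The sign is positive for top and left sides and negative for bottom and right sides. For type $*$ it is positive at NW bands and negative at hub bands.
A band is involved in at most five terms.

The function $\Psi$ is the sum of $q(\chi_b)$ over forbidden bands and of $q(\chi_b)+q(\chi_{b'})-q(\chi_b\pm\chi_{b'})$ over incompatible pairs.
Each of these summands is nonnegative, and it is at least 1 when all the coordinates in it are nonzero.

Choose an integer $C$ such that, for each of the given menus, the number of bands is at most $C$, the sum of $Q^\nu$ over all terms is at most $C$, and $\rho(R,\chi)\geqslant4s+4-C$ for all $\chi$.
None of these conditions involves $M$. Now fix $M\geqslant10^9C^4$. This completes the definition of the knots.

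\subsection{A fact about cancellation}

\begin{Lem}\label{cancel} Suppose fewer than $Q$ terms have nonzero functionals that span the same line, and their sum is the zero function.
Then they fall into pairs with equal types, opposite signs, and functionals equal up to sign.\end{Lem}

\textbf{Proof.} Write the terms as $\epsilon_jQ^{\nu_j}f(a_jx)$ with $\epsilon_j=\pm1$ and $a_j\neq0$.
The sum is $\sum_\nu Q^\nu f_\nu(x)$, where each $f_\nu$ takes integer values of absolute value less than $Q$. So every $f_\nu$ vanishes.

Fix $\nu$. Let $\theta(x)$ be the sum of the $\epsilon_j$ over the terms of type $\nu$ with $a_jx=\pm1$. Then $f_\nu(x)=\theta(x)-\theta(x/2)$, so $\theta$ is invariant under multiplication by 2.
Its support consists of fewer than $2Q$ nonzero elements, while the order of 2 modulo $p$ exceeds $2Q$. Hence $\theta=0$, which is the claim.\hfill$\Box$

\subsection{Restriction on the characters by genus}

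Let $K$ be a connected sum of $n$ of our knots, and let $h=\gtop(K)$.
Formula \eqref{formula} holds for $K$, with $R$, $\Phi$ and $\Psi$ summed over the summands.
Take $U$ from Proposition \ref{gilmer}, so that $\dim U\geqslant s+m+2n-h$. We regard coordinates and functionals of terms as elements of $U^*$.

Call a summand \emph{legal} if all its bands with nonzero coordinate in $U^*$ lie in one $B_o$, and select such an option $o$.
For an illegal summand select any option. Let $u$ be the number of illegal summands.

For a line $\ell\subset U^*$, let $\Phi_\ell$ be the sum of the terms whose functionals span $\ell$. Call $\ell$ \emph{unbalanced} if $\Phi_\ell\neq0$.
Let $k$ be the dimension of the span of the unbalanced lines.
Let $U_0\subset U$ be the subspace on which the unbalanced lines and all coordinates of illegal summands vanish. Its codimension is at most $k+Cu$.
Put $$D=m+2n-c-\dim U_0.$$ The lower bound on $\dim U$ gives our first inequality,
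\begin{equation}\label{first}h-s-c\geqslant D-C(u+k).\end{equation}

\begin{Lem}\label{structure} We have $D\geqslant0$, and the selected tiles have a gluing with defect $d\leqslant4160D$.
Moreover, there are a set $Z$ of at most $4161D$ summands and a set $\mathcal{I}$ of bands whose coordinates form a basis of $U_0^*$, such that each summand outside $Z$ is legal and satisfies:

(1) the light bands of its option belong to $\mathcal{I}$;

(2) the coordinate of each heavy band of its option is equal on $U$, up to sign, to the coordinate of a hub band in $\mathcal{I}$;

(3) none of its terms lies on an unbalanced line.\end{Lem}

\textbf{Proof.} We consider only the bands of the selected sets $B_o$ and the terms involving them, since all others vanish on $U_0$.
Until the last paragraph, functionals are restricted to $U_0$.
The terms on a line of $U_0^*$ are the terms on a union of balanced lines of $U^*$, so their sum is zero.
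Call a line \emph{crowded} if it carries at least $Q$ terms.
A \emph{class} is a nonempty set consisting of all the heavy bands whose coordinates span a given line.

\emph{Counting dimensions.} Give weight $\frac18$ to SW and SE bands and weight $\frac14$ to the other heavy bands. The total weight is $m$.
Suppose the line of a class is not crowded. By Lemma \ref{cancel}, its one-band terms cancel in pairs. Counting them by type shows that
$$\#\mathrm{hub}=\#\mathrm{NW}=\#\mathrm{NE}=\#\mathrm{SW}+\#\mathrm{S}=\#\mathrm{SE}+\#\mathrm{S}$$
in this class. The common value is a positive integer, equal to the weight of the class. If it is 1, call the class \emph{perfect}.
A perfect class consists of a hub band and the corner bands of a vertex.
Its one-band terms have distinct types, except that each type that occurs does so once with each sign.
These pairs connect all its bands, so all its coordinates agree up to sign.
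The vertices of the perfect classes form our gluing.

Let $\beta$ be the total weight of the heavy bands that lie in no perfect class. There are at most $8\beta$ such bands, and there are $m-\beta$ perfect classes.
Let $P$ be the span of the perfect lines, and write $\dim P=m-\beta-e$.
At most $\beta/2$ imperfect classes have uncrowded lines.
Every term on a line not contained in $P$ involves a band in no perfect class. So at most $5\cdot8\beta/Q=\beta/4$ crowded lines lie outside $P$.
Thus the heavy coordinates span a space of dimension at most $m-\beta/4-e$.
There are $2n-c$ light coordinates. Say they span a space of dimension $2n-c-e'$ modulo the heavy ones. Then
$$D\geqslant\beta/4+e+e'\geqslant0.$$

\emph{Bounding the defect.} Choose $\mathcal{I}$ to consist of the hub bands of all but $e$ perfect classes, some further heavy bands, and all but $e'$ light bands.
Call a heavy band \emph{good} if it lies in a perfect class whose hub band is in $\mathcal{I}$.
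At most $8\beta+5e\leqslant32D$ heavy bands are not good.
Call a term \emph{good} if all its bands are good, and \emph{bad} otherwise. There are at most $160D$ bad terms.

Write $\xi_v$ for the basis element belonging to a vertex $v$ of good bands.
The functional of a good term is $\pm\xi_v$ or $\pm\xi_v\pm2\xi_w$, where possibly $v=w$. It is never zero.
Good terms on the same line involve the same vertices, so a line carries at most 25 of them.
Call a term \emph{suspect} if it is bad or shares its line with a bad term. There are at most $26\cdot160D=4160D$ suspect terms.

Consider a tile with no suspect term. Its corners lie in vertices of the gluing.
Take one of its sides with two corners, running from $v$ to $w$.
The term $\pm\xi_v\pm2\xi_w$ of this side lies on an uncrowded line that carries only good terms.
By Lemma \ref{cancel}, it is matched with a good term of the same type and opposite sign, whose functional is the same up to sign.
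That functional determines the ordered pair $(v,w)$. So the matching term belongs to a side of the opposite kind running from $v$ to $w$, and this side is paired with ours at both ends.
Hence the tile is regular, and $d\leqslant4160D$.

\emph{The set $Z$.} Let $Z$ consist of the summands that have a suspect term, or a selected light band outside $\mathcal{I}$.
Then $|Z|\leqslant4161D$, and (1) is clear. An illegal summand belongs to $Z$, since its hub bands vanish on $U_0$.
For a summand outside $Z$, the selected terms are nonzero on $U_0$ and the others vanish on $U$. This gives (3).

For (2), take a selected heavy band of such a summand. Its class is perfect, and its line in $U_0^*$ carries at most 25 terms, all good.
On $U$, these terms are distributed among balanced lines that carry no other terms. Lemma \ref{cancel} applies to each of these lines.
So the two one-band terms of each type have functionals that agree up to sign on $U$. It follows that all the coordinates of the class do.\hfill$\Box$

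\medskip

We now choose a character at random. The distribution is a finite version of a Riesz product.

\medskip

\textbf{Proof of Theorem \ref{main}(2).} Choose a basis $\xi_1,\xi_2,\cdots$ of the annihilator of $U_0$ in $U^*$ such that $\xi_1,\cdots,\xi_k$ span unbalanced lines.
Together with the coordinates in $\mathcal{I}$, it gives a basis of $U^*$. So we can specify $\chi\in U$ by its values on these functionals.

Set the coordinate $z$ equal to 1 in each summand outside $Z$ with price 1. Set the other coordinates in $\mathcal{I}$ equal to 0.
The values of the $\xi_j$ are independent and random. For $j>k$ the value is uniform.
For $j\leqslant k$, the function $\Phi_\ell$ on the line of $\xi_j$ is nonzero and integer valued, and it has mean zero because $f$ does.
So it is at least 1 at some value of $\xi_j$. Take that value with probability $\epsilon=M^{-1/2}$, and take a uniform value otherwise.

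By Lemma \ref{structure}, on each summand outside $Z$ the character $\chi$ is 0 if the price is 0, and $\chi^z$ if the price is 1. Hence \eqref{base} gives
$$\rho(R,\chi)\geqslant4s+4c-C|Z|.$$

Each of the lines of $\xi_1,\cdots,\xi_k$ contributes at least $\epsilon$ to the expectation of $\Phi$.
A generator of any other unbalanced line $\ell$ involves at least two of the $\xi_j$.
It is uniform as soon as one of them is chosen uniformly, so $\ell$ contributes at least $-\epsilon^2\max|\Phi_\ell|$.
All terms on unbalanced lines belong to summands in $Z$. Therefore
$$M\,\mathbb{E}(\Phi)\geqslant\sqrt M\,k-C|Z|.$$

An illegal summand has a forbidden band, or an incompatible pair of bands, with nonzero coordinates in $U^*$.
These coordinates are combinations of the $\xi_j$, so each vanishes at $\chi$ with probability at most $\epsilon+1/p\leqslant\frac14$.
Therefore $M\,\mathbb{E}(\Psi)\geqslant Mu/2\geqslant\sqrt M\,u$.

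Since $\rho(K,\chi)\leqslant4h$ on $U$ and $2|Z|\leqslant10^4D$, taking expectations in \eqref{formula} gives our second inequality,
\begin{equation}\label{second}4(h-s-c)\geqslant\sqrt M\,(u+k)-10^4CD.\end{equation}
Add $3\cdot10^4C$ times \eqref{first} to \eqref{second}. As $\sqrt M\geqslant3\cdot10^4C^2$, we get
$$(3\cdot10^4C+4)(h-s-c)\geqslant2\cdot10^4CD.$$
Hence $h-s-c\geqslant D/2\geqslant10^{-4}d$.\hfill$\Box$

\section{Applying the obstruction to concrete families of tiles}

Fix a gluing. If the NE corner of a tile $T$ lies in a vertex, let $T^+$ be the tile whose NW corner lies in that vertex.
The \emph{children} of a regular tile are the tiles whose tops are paired with its bottom sides, listed from left to right.
The following facts are immediate from the definitions.

The map $T\mapsto T^+$ is injective, and a tile occurs at most once as a child.
Consecutive children of a tile have the form $S,S^+$.
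Suppose $T$ and $T^+$ are regular and have no blank top or bottom. If $S$ is the last child of $T$, then $S^+$ is the first child of $T^+$.

\subsection{Domino systems}

\

\textbf{Proof of Theorem \ref{undecidable}.} Given a domino system, let $K$ be the knot of the menu in Example \ref{domino}, and put $s=\frac12\sigma(K)>0$.
A diagram of $K$ can be computed from the system. Indeed, the three pieces involved and the two basic companion knots do not depend on the system.
By additivity of $\rho$, a valid constant $C$ can be written down in terms of the numbers of tiles and labels and of finitely many fixed constants. This determines $M$.

Suppose the system tiles the plane. An $l\times l$ square is a patch with $m=l^2$ and $V=(l-1)^2$.
So $g_4(l^2K)\leqslant l^2s+2l$, and $\gst(K)=\gsttop(K)=s$.

Suppose it does not. Then for some $l$ it tiles no $l\times l$ square.
Take any gluing of $n$ tiles and any tile $T$ in it. Let $T_{a,b}$ be obtained from $T$ by passing $b$ times to the child and then applying $S\mapsto S^+$ $a$ times.
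If the $T_{a,b}$ with $0\leqslant a,b<l$ were all defined and regular, they would tile a square, by the facts above.
So one of them is defined and irregular. Each map $T\mapsto T_{a,b}$ is injective, whence $n\leqslant l^2d$.
Theorem \ref{main}(2) gives $\gst(K)\geqslant\gsttop(K)\geqslant s+10^{-4}l^{-2}$.

By Berger's theorem \cite{Ber}, no algorithm decides whether a domino system tiles the plane.\hfill$\Box$

\subsection{A substitution}

Let $\phi=\frac{1+\sqrt5}2$. Use the horizontal labels $a,b$ and the following five tiles. Each has the same vertical label on both sides.
$$\begin{array}{c|ccccc}
&A&B&A'&B'&O\\\hline
\text{top}&a&b&a&b&\text{blank}\\
\text{bottom}&aab&ab&\text{blank}&\text{blank}&a\\
\text{vertical label}&1&1&2&2&3
\end{array}$$
We call $A$ and $B$ \emph{inner} tiles, $A'$ and $B'$ \emph{leaves}, and $O$ a \emph{root}.

Put $\psi(a)=1$ and $\psi(b)=-\phi$. The sum of $\psi$ over the bottom of an inner tile is $\phi^{-2}$ times its value on the top.
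This contraction is the usual source of bounded discrepancy for Pisot substitutions, as in \cite{Rau}. We need a form of it that survives errors in the gluing.

Given a gluing, define $w(T)\in[0,1]$ for each tile with a top side as follows.
Starting from $T$, pass from a regular inner tile to its first child for as long as possible.
If this ends at a leaf after $j$ steps, put $w(T)=\phi^{-2j}$. Otherwise put $w(T)=0$.
Let $\Omega$ be the sum of $w$ over the children of the regular roots, and let $\Delta=\#A'-\phi\,\#B'$.

\begin{Lem}\label{discrepancy} Suppose a family of these tiles has as many top sides as bottom sides. Then every gluing satisfies $|\Delta-\Omega|\leqslant17d$.\end{Lem}

\textbf{Proof.} Put $\nabla(T)=|w(T^+)-w(T)|$ when $T^+$ is defined, and $\nabla(T)=0$ otherwise.
Suppose $T$ and $T^+$ are both regular. They share a vertical label, so they are both leaves or both inner.
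In the first case $\nabla(T)=0$. In the second case $\nabla(T)\leqslant\phi^{-2}\sum\nabla(S)$, where $S$ runs over the children of $T$.
At most $2d$ other tiles have $\nabla(T)\neq0$. Summing gives $\sum\nabla\leqslant\phi^{-2}\sum\nabla+2d$, so $\sum\nabla\leqslant4d$.

Let $\pi(T)$ be $w(T)$ times the value of $\psi$ on the top of $T$.
For a regular inner tile $T$ with first child $S_1$, the number $\pi(T)$ is $w(S_1)$ times the sum of $\psi$ over the bottom of $T$. Hence
$$\Bigl|\pi(T)-\sum\pi(S)\Bigr|\leqslant3\sum\nabla(S),$$
where both sums run over the children of $T$.

Now sum $\pi$ over all tiles with a top side, in two ways.
First, the sum is $\Delta$ plus the sum over the regular inner tiles.
Second, it is $\Omega$, plus the sum over the children of regular inner tiles, plus the sum over the tiles that are not children.
The irregular tiles have at most $3d$ bottom sides, so at most $3d$ tiles with a top side are not children.
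Thus $|\Delta-\Omega|\leqslant3\cdot4d+3\phi d\leqslant17d$.\hfill$\Box$

\medskip

Let $L=10^5$. We use two menus.
The first has size $6L$ and two options: $2L$ copies of $\{A,A',B'\}$ at price 0, and $3L$ copies of $\{B,A'\}$ at price 1.
The second has size 1 and the single option $\{O,A'\}$ at price 0.
Let $K_1$ and $K_2$ be the knots given by Theorem \ref{main}, and put $s_j=\frac12\sigma(K_j)$.

A selection for $nK_1\#rK_2$ with total price $c$ has $\#A'=2L(n-c)+3Lc+r$ and $\#B'=2L(n-c)$. Therefore
\begin{equation}\label{price}c=\theta n+\frac{\Delta-r}{\Lambda},\qquad\text{where }\theta=2\phi^{-4}=7-3\sqrt5\text{ and }\Lambda=L\phi^3.\end{equation}
Let $\|\cdot\|$ denote either $\gst$ or $\gsttop$. For rational $x\geqslant0$, define
$$\Theta(x)=\|K_1+xK_2\|-(s_1+\theta)-x\left(s_2-\Lambda^{-1}\right).$$

\begin{Prop}\label{lower} $\Theta(0)\geqslant0$, and $\Theta(x)>0$ for $x>0$.\end{Prop}

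\textbf{Proof.} Apply Theorem \ref{main}(2) to $nK_1\#rK_2$, where $r=xn$.
By \eqref{price}, Lemma \ref{discrepancy} and the inequality $18/\Lambda<10^{-4}$, we have
$$\gtop(nK_1\#rK_2)-n(s_1+\theta)-r\left(s_2-\Lambda^{-1}\right)\geqslant\frac{\Delta}{\Lambda}+10^{-4}d\geqslant\frac{\Omega+d}{\Lambda}.$$
This proves $\Theta(0)\geqslant0$.

Let $x>0$, and fix $j$ with $jx/2\geqslant6L+x$.
From each root, follow the chain of first children until it reaches a leaf or an irregular tile.
A tile has at most one parent and a root has none, so these chains are finite and disjoint.
At most $d$ of them contain an irregular tile.
There are $(6L+x)n$ tiles with a top side, so at most $r/2$ chains contain more than $j$ such tiles.
Each remaining chain contributes at least $\phi^{-2j}$ to $\Omega$. Hence $\Omega+d\geqslant\phi^{-2j}r/2$, and $\Theta(x)\geqslant\phi^{-2j}x/(2\Lambda)$.\hfill$\Box$

\begin{Prop}\label{upper} There are positive rationals $x_j\to0$ with $\Theta(x_j)\leqslant\phi^{-2j}x_j/\Lambda$.\end{Prop}

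\textbf{Proof.} Start with a row of $r$ roots. Add $j$ rows of inner tiles and then a row of leaves, each row matching the bottom of the row above it.
This is a patch with $\Delta=\phi^{-2j}r$. All its NW corners lie in vertices, except for the $j+1$ on its left edge.

Let $a_j$ and $b_j$ be the numbers of tiles $A$ and $B$ below one root.
Counting the top and bottom sides with each label shows that there are $a_j+b_j+1$ tiles $A'$ and $a_j$ tiles $B'$ below it.
So each root, with the tiles below it, makes up one copy of $\{O,A'\}$, $a_j$ copies of $\{A,A',B'\}$ and $b_j$ copies of $\{B,A'\}$.

Take $r=6Ll$ and $n=(3a_j+2b_j)l$. Then the patch consists of exactly the tiles of a selection for $nK_1\#rK_2$. Theorem \ref{main}(1) and \eqref{price} give
$$g_4(nK_1\#rK_2)\leqslant n(s_1+\theta)+r\left(s_2-\Lambda^{-1}\right)+\phi^{-2j}r/\Lambda+j+1.$$
Divide by $n$ and let $l\to\infty$. This proves the claim with $x_j=6L/(3a_j+2b_j)$.\hfill$\Box$

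\medskip

\textbf{Proof of Theorem \ref{irrational}.} A seminorm on a finite dimensional space is continuous, so Proposition \ref{upper} gives $\Theta(0)\leqslant0$.
With Proposition \ref{lower}, this shows $\Theta(0)=0$. That is, $\|K_1\|=s_1+7-3\sqrt5$ for both seminorms.\hfill$\Box$

\medskip

\textbf{Proof of Theorem \ref{ball}.} Suppose the unit ball on the span of $K_1$ and $K_2$ is a finite sided polyhedron.
Then $\|\cdot\|$ is a maximum of finitely many linear functions there. Since $\Theta(0)=0$, it follows that $\Theta(x)=\kappa x$ for some constant $\kappa$ and all small $x\geqslant0$.
Proposition \ref{lower} gives $\kappa>0$, while Proposition \ref{upper} gives $\kappa\leqslant0$. This is a contradiction.\hfill$\Box$

\end{document}
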